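\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\gH}{{\mathfrak H}}
\newcommand{\la}{\lambda}
\newcommand{\sign}{\operatorname{sign}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The Camassa--Holm equation in the energy space]{Action--angle variables for the Camassa--Holm equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the conservative Camassa--Holm equation on the line for arbitrary data of finite energy, with no condition on sign or decay. We prove that the spectrum and a sequence of renormalized angles are global coordinates on this phase space. The only constraint on them is $\sum\la_n^{-2}<\infty$. When one pair is set aside, they produce canonical variables which linearize the flow. The last angle exists as a continuous function exactly on the spectral classes with $\sum|\la_n|^{-1}<\infty$. As an application, every solution with initial data in $H^1$ splits into a train of peakons in the $H^1$ norm.
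\end{abstract}
\maketitle

\section{Introduction.}

\subsection{\bf The problem.}
The Camassa--Holm (CH) equation, \cite{CH}, is the conservation law
\begin{equation}\label{ch}
v^\bullet+DQ=0,\qquad Q=\tfrac12v^2+R\big[v^2+\tfrac12(Dv)^2\big].
\end{equation}
Here $D$ and $\bullet$ are the derivatives in $x$ and $t$, and $R$ is convolution with $\frac12e^{-|x|}$. Put $m=v-D^2v$ and $\|v\|^2=\int v^2+(Dv)^2\,dx$. Then \eqref{ch} reads $m^\bullet+\{m,\HH\}=0$, where $\HH=\frac12\|v\|^2$ and
\begin{equation}\label{pb}
\{A,B\}=\int\frac{\delta A}{\delta m}\,(mD+Dm)\,\frac{\delta B}{\delta m}\,dx.
\end{equation}

In answer to a question of Arnold, Vaninsky \cite{V} used Jacobi ellipsoidal coordinates to construct canonical variables for this system. His data satisfy $m\ge0$ and $\int m\,e^{|x|}dx<\infty$. The Hamiltonian, however, is finite for every $v\in H^1(\R)$.

\smallskip\noindent
{\bf Problem.} {\it Do action--angle variables exist on the whole space of data of finite energy?}

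\smallskip\noindent
We show that the answer is yes for all pairs of variables but one, and no for the last pair. We also identify the spectral classes on which the last pair survives.

\subsection{\bf The energy space.}
When a wave breaks, part of its energy concentrates on a null set. The phase space $\E$ therefore consists of pairs $p=(v,\mu)$, where $v\in H^1(\R)$ is real and $\mu$ is a finite measure such that
$$
\beta=\mu-\big(v^2+(Dv)^2\big)dx\ \ge\ 0 .
$$
We identify $H^1$ with the set where $\beta=0$. We say that $p_k\to p$ {\it locally} if the energies $\mu_k(\R)$ are bounded, $v_k\to v$ locally uniformly and $\mu_k\to\mu$ vaguely. Every sequence of bounded energy has a locally convergent subsequence. We say that $p_k\to p$ {\it in} $\E$ if in addition $\mu_k(\R)\to\mu(\R)$. On $H^1$ this is convergence in norm.

Every $v_0\in H^1$ gives rise to a unique conservative solution $p(t)=(v(t),\mu_t)$, $t\in\R$, see \cite{BC,HR,BCZ}. It is a continuous curve in $\E$, with $\mu_t(\R)=\|v_0\|^2$ for all $t$ and $\beta_t=0$ for almost all $t$. If initial data converge in $H^1$, then the solutions $v$ converge locally uniformly in $(x,t)$.

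\subsection{\bf The spectral problem. Earlier work.}
The spectrum $\sigma$ of $p\in\E$ is the set of $z$ for which
\begin{equation}\label{sp}
-D^2f+\tfrac14f=z\,mf+z^2\beta f
\end{equation}
has a nontrivial solution in $H^1(\R)$. It is real and discrete, and we label it
$$
\dots<\la_{-2}<\la_{-1}<0<\la_1<\la_2<\dots.
$$
Either half may be finite or empty. For a missing index we put $1/\la_n=0$. The {\it spectral class} $\E_\sigma$ consists of all points with spectrum $\sigma$.

A {\it multipeakon} is a point for which $m$ and $\beta$ are supported on a finite set. We call $p$ {\it elementary} if it is a multipeakon, or if $m\in C_c^\infty$ and $\beta=0$. For such $p$ there are solutions $J_\pm(z,x)$ equal to $e^{\mp x/2}$ near $\pm\infty$, and $J_-=c_nJ_+$ at $z=\la_n$. The variables
$$
I_n=-1/\la_n,\qquad \Theta_n=\log|c_n|
$$
are, up to the sign of $\Theta_n$, the action--angle variables of \cite{V}.

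Multipeakons were integrated by Beals, Sattinger and Szmigielski \cite{BSS} and, through collisions, by Eckhardt and Kostenko \cite{EK1}. We use the following results of theirs. For every finite $\sigma\subset\R\setminus\{0\}$ and every $\Theta\in\R^\sigma$ there is exactly one multipeakon with these data. It has $\beta=0$ for a dense set of $\Theta$, namely off the zeros of finitely many Hankel determinants. The conservative flow preserves multipeakons and their spectra, and $\Theta_n^\bullet=1/(2\la_n)$.

Eckhardt \cite{E1} extended the spectral transform to data of arbitrary sign which decay exponentially at both ends. Eckhardt and Kostenko \cite{EK5} allow very general behavior at one end, but need exponential decay at the other; see also \cite{CEK}. Eckhardt \cite{E2} solved a coupling problem which is essentially equivalent to the inverse problem when $\sum|\la_n|^{-1}<\infty$. A general point of $\E$ is covered by none of these results. For such a point the solutions $J_\pm$ need not exist.

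\subsection{\bf Global coordinates.}
For elementary data put
\begin{equation}\label{ren}
\theta_n=\Theta_n-\la_nb,\qquad b=\int\sign(x)\,v(x)\,dx.
\end{equation}
Neither term makes sense on all of $\E$. Their difference does, and it is defined in Section 2.

Let $\mathcal S$ be the set of pairs $(\sigma,\theta)$, where $\sigma\subset\R\setminus\{0\}$ satisfies $\sum\la_n^{-2}<\infty$ and $\theta\in\R^\sigma$ is arbitrary. Convergence in $\mathcal S$ means that the sequences $(1/\la_n)$ converge in $\ell^2$, and that $\theta_n$ converges for each index $n$ present in the limit.

\begin{thm}\label{A}
The map $p\mapsto(\sigma,\theta)$ is a bijection of $\E$ onto $\mathcal S$, continuous in both directions, and $\mu(\R)=\frac12\sum\la_n^{-2}$. In particular, every spectral class $\E_\sigma$ is homeomorphic to $\R^\sigma$.
\end{thm}

\subsection{\bf Action--angle variables.}
Fix an index $j$. On the open set where $\la_j$ is present, put
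$$
\vartheta_n=\theta_n-\frac{\la_n}{\la_j}\,\theta_j,\qquad n\ne j .
$$
By Theorem \ref{A}, the pairs $(I_n,\vartheta_n)$ together with $(I_j,\theta_j)$ are continuous coordinates on this set. The integral \eqref{pb} requires regular data. So bracket relations are understood on the dense set where $m\in C_c^\infty$, with no restriction on the sign of $m$.

\begin{thm}\label{B}
For $n,k\neq j$,
$$
\{I_n,I_k\}=0,\qquad\{\vartheta_n,\vartheta_k\}=0,\qquad\{\vartheta_n,I_k\}=\delta_n^k .
$$
Along the conservative solution with any initial data $v_0\in H^1$ the spectrum is constant, and
$$
\theta_n(t)=\theta_n(0)+\frac{t}{2\la_n}-2\la_n\int_0^tQ(0,s)\,ds .
$$
Thus every $\vartheta_n$ is a linear function of time.
\end{thm}

The next theorem decides when the exceptional pair can be avoided.

\begin{thm}\label{C}
Let $\sum\la_n^{-2}<\infty$.

{\rm(a)} If $\sum|\la_n|^{-1}<\infty$, then the $\Theta_n$ extend by continuity from the multipeakons with spectra $\sigma\cap[-T,T]$, $T>0$, to $\E_\sigma$. They map $\E_\sigma$ homeomorphically onto $\R^\sigma$. For initial data in $\E_\sigma\cap H^1$ one has $\Theta_n(t)=\Theta_n(0)+t/(2\la_n)$.

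{\rm(b)} If $\sum|\la_n|^{-1}=\infty$, then every $p\in\E_\sigma$ is the limit of two sequences of multipeakons $p_k^+$ and $p_k^-$, with common spectra $\sigma\cap[-T_k,T_k]$, such that $|\Theta_n(p_k^+)-\Theta_n(p_k^-)|\to\infty$ for every $n$.
\end{thm}

On multipeakons, an angle conjugate to $I_n$ and commuting with the other actions differs from $\Theta_n$ by a function of the spectrum. By (b), no such angle is bounded near a point with $\sum|\la_n|^{-1}=\infty$. These points are dense in $\E$ by Theorem \ref{A}. Hence no open subset of $\E$ carries a continuous angle conjugate to the full system of actions.

\subsection{\bf Trains of peakons.}
McKean conjectured that solutions of \eqref{ch} split into peakons. Eckhardt and Teschl \cite{ET1,ET2} proved this when $m$ is a finite measure, and Eckhardt \cite{E1} noted the extension to conservative solutions with exponential decay. Molinet \cite{M} proved asymptotic stability of peakons under conditions on the sign of $m$. The following result needs no hypothesis on the data.

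\begin{thm}\label{D}
Let $v_0\in H^1$. For each eigenvalue $\la_n$ there is a function
\begin{equation}\label{pos}
q_n(t)=\frac t{2\la_n}+2\la_n\int_0^{t/(2\la_n)}v_0(x)\,dx+O(|t|^{1/3}),\qquad t\to\pm\infty,
\end{equation}
such that for every finite set $N$ of indices
$$
\lim_{t\to\pm\infty}\Big(\Big\|v(t)-\sum_{n\in N}\frac{e^{-|\cdot-q_n(t)|}}{2\la_n}\Big\|^2+\beta_t(\R)\Big)=\sum_{n\notin N}\frac1{2\la_n^2}.
$$
\end{thm}

The right side tends to zero as $N$ exhausts the spectrum, so no energy is left for radiation. If $v_0\sim x^{-\alpha}$ at $+\infty$ with $\frac12<\alpha<\frac23$, then the integral in \eqref{pos} exceeds the error term for $t/\la_n>0$. In this case the peakon has no asymptotic phase.

\subsection{\bf Organization of the paper.}
Section 2 constructs the angles. Section 3 contains the main estimate, which concerns ellipsoidal coordinates. Theorems \ref{A}, \ref{B}, \ref{C} and \ref{D} are proved in Sections 4, 5, 6 and 7. Section 8 applies them to the mixed boundary conditions of \cite{V}. A prime always denotes the derivative in $z$. An $R$--function is an analytic function with nonnegative imaginary part in the upper half--plane.

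\section{The spectral problem}

We read $m$ as the functional $m(h)=\int vh+Dv\,Dh\,dx$, and put $f^{[1]}=Df-z(Dv)f$. For $y_1=e^{-zv}f$ and $y_2=e^{zv}f^{[1]}$, equation \eqref{sp} becomes
\begin{equation}\label{sys}
Dy_1=e^{-2zv}y_2,\qquad Dy_2=e^{2zv}\big(\tfrac14-zv+z^2v^2-z^2\mu\big)y_1 .
\end{equation}
So the solutions form a two--dimensional space, and the Wronskian $[f,g]=fDg-gDf$ of two solutions is constant. If both are in $H^1$ near the same end, then the Wronskian is integrable there, and the solutions are proportional.

Following \cite{EK3}, we work in $\gH=H^1(\R)\oplus L^2(\beta)$, where the squared norm of $(f,g)$ is $\int|Df|^2+\frac14|f|^2\,dx+\int|g|^2d\beta$. The unit vector $e_x=(e^{-|\cdot-x|/2},0)$ represents the evaluation $f(x)$. Let $K$ be the self--adjoint operator with the quadratic form
$$
m(|f|^2)+2\,\mathrm{Re}\int f\bar g\,d\beta .
$$
The equation $(1-zK)(f,g)=0$ says that $g=zf$ and $f$ solves \eqref{sp}. Thus the nonzero eigenvalues of $K$ are the numbers $1/\la_n$, and they are simple.

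If $m=\sum m_i\delta_{x_i}$ is a finite sum, then the upper left block of $K$ has squared Hilbert--Schmidt norm $\sum m_im_ke^{-|x_i-x_k|}=2\|v\|^2$. By density this holds for all $v\in H^1$. Each off--diagonal block contributes $\int\|e_x\|^2d\beta=\beta(\R)$. This gives the trace formula
\begin{equation}\label{tr}
\sum\la_n^{-2}=2\mu(\R).
\end{equation}

Let $\gH_\pm$ consist of the pairs which vanish outside the open half--line $\R_\pm$. Let $K_\pm$ be the compression of $K$ to $\gH_\pm$, and let $\sigma_\pm$ be the set of reciprocals of its nonzero eigenvalues. The eigenfunctions solve \eqref{sp} on $\R_\pm$ and vanish at $0$, so these eigenvalues are simple. We have
$$
e_0^\perp=\gH_-\oplus\gH_+\oplus L^2(\beta|_{\{0\}}),
$$
and the compression of $K$ to $e_0^\perp$ is $K_-\oplus K_+\oplus0$. Denote by $k_\pm$ the projection of $Ke_0$ onto $\gH_\pm$. Define
$$
W(z)=\prod_{\la\in\sigma}\Big(1-\frac z\la\Big)e^{z/\la},\qquad
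\Phi_\pm(z)=e^{zv(0)}\prod_{\nu\in\sigma_\pm}\Big(1-\frac z\nu\Big)e^{z/\nu},
$$
$$
M_\pm(z)=z\langle(1-zK_\pm)^{-1}k_\pm,k_\pm\rangle=\gamma_\pm z+\sum_{\nu\in\sigma_\pm}\frac{z\rho^\pm_\nu}{1-z/\nu},
$$
and $G(z)=\langle(1-zK)^{-1}e_0,e_0\rangle$. Note that $zG$ is an $R$--function and that $\langle Ke_0,e_0\rangle=2v(0)$. Cramer's rule and the Schur complement formula give
\begin{equation}\label{G}
G=\frac{\Phi_-\Phi_+}{W},\qquad \frac1G=1-2zv(0)-z^2\beta(\{0\})-zM_--zM_+ .
\end{equation}
In the first identity the factor $e^{2zv(0)}$ accounts for the difference of the traces of $K$ and of its compression. The identity is clear for operators of finite rank, and it passes to limits in the Hilbert--Schmidt norm.

\begin{lem}\label{sol}
There are solutions $\phi_\pm(z,x)$ of \eqref{sp}, real entire in $z$ and nontrivial for every $z$, whose norms in $H^1(\R_\pm)$ are bounded in terms of $|z|$ and $\mu(\R)$. They satisfy $[\phi_+,\phi_-]=W$ and
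\begin{equation}\label{init}
\phi_\pm(z,0)=\Phi_\pm(z),\qquad \pm\phi_\pm^{[1]}(z,\pm0)=\Phi_\pm(z)\big(-\tfrac12+zv(0)+zM_\pm(z)\big).
\end{equation}
Moreover $\rho_\nu^\pm>0$ for all $\nu\in\sigma_\pm$.
\end{lem}

\begin{proof}
We treat the sign $+$. The vector $\Phi_+(z)\big(e_0+z(1-zK_+)^{-1}k_+\big)$ is entire in $z$. The inequality $|(1-w)e^w|\le e^{|w|^2/2}$ and \eqref{tr} bound it in terms of $|z|$ and $\mu(\R)$. Applying $1-zK$ to it gives a vector orthogonal to $\gH_+$. So its first component solves \eqref{sp} on $\R_+$. We continue this solution to $\R$ and call it $\phi_+$.

For a solution $f\in H^1(\R_+)$ and $h=e^{-x/2}$, integration by parts gives
$$
f^{[1]}(+0)=-\tfrac12f(0)+z\int_0^\infty\big(vfh+Dv\,D(fh)\big)dx+z^2\int_{\R_+}fh\,d\beta .
$$
For $f=\phi_+$ this is \eqref{init}, because $\int_0^\infty(v-Dv)e^{-x}dx=v(0)$. For the normalized eigenfunction $f$ corresponding to $\nu\in\sigma_+$ it gives $\nu^2\rho^+_\nu=|f^{[1]}(+0)|^2>0$. Hence the two quantities in \eqref{init} never vanish together. Finally, $f^{[1]}$ jumps by $-z^2\beta(\{0\})f(0)$ at the origin, so \eqref{G} and \eqref{init} give $[\phi_+,\phi_-]=W$.
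\end{proof}

Now we can define the angles for every $p\in\E$:
\begin{equation}\label{ang}
\phi_-(\la_n,\cdot)=\eta_n\,\phi_+(\la_n,\cdot),\qquad\theta_n=\log|\eta_n| .
\end{equation}
The Green function on the diagonal is $\langle(1-zK)^{-1}e_x,e_x\rangle=\phi_-\phi_+/W$. Comparing residues, we find $\sign\eta_n=-\sign(\la_nW'(\la_n))$.

Suppose that $p$ is elementary. Then $J_\pm/\phi_\pm$ is an entire function of $z$ without zeros, and $J_\pm(z,0)$ has order at most $\frac12$. Therefore $J_\pm(z,0)=\prod_{\sigma_\pm}(1-z/\nu)$. The first term of the Neumann series for $J_\pm$ gives $\sum_{\sigma_\pm}1/\nu=\int_{\R_\pm}(1-e^{-|x|})\,dm$. Hence
\begin{equation}\label{b}
\sum_{\nu\in\sigma_+}\frac1\nu-\sum_{\nu\in\sigma_-}\frac1\nu=\int\sign(x)\,v\,dx=b .
\end{equation}
It follows that $\eta_n=c_ne^{-\la_nb}$, so \eqref{ang} agrees with \eqref{ren}.

The next lemma describes the energy which escapes to infinity under local convergence.

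\begin{lem}\label{lim}
Let $p_k\to p$ locally. Then, along a subsequence and locally uniformly,
$$
\phi^k_\pm(z,x)\to E_\pm(z)\phi_\pm(z,x),\qquad W_k\to E_-E_+W .
$$
Each $E_\pm$ has the form $e^{-\kappa z^2}\prod(1-z/\nu)e^{z/\nu}$ with $\kappa\ge0$ and real $\nu$. If $p_k\to p$ in $\E$, then $E_\pm=1$ and the data $(\sigma,\theta)$ converge in $\mathcal S$.
\end{lem}

\begin{proof}
By Lemma \ref{sol}, the vectors $(y_1,y_2)$ corresponding to $\phi_\pm^k$ are bounded in $L^2$ on a unit interval of $\R_\pm$. Apply Gronwall's inequality to \eqref{sys}. On compact sets of $z$ and $x$, the functions $y_1$ are bounded and uniformly Lipschitz, and the functions $y_2$ are bounded and have uniformly bounded variation. The theorems of Montel, Arzel\`a--Ascoli and Helly allow us to pass to the limit in \eqref{sys} and in the Wronskian.

The limit of $\phi_\pm^k$ is entire in $z$, solves \eqref{sp} for $p$, and lies in $H^1(\R_\pm)$. So it equals $E_\pm\phi_\pm$, and $E_\pm$ is entire because $\phi_\pm(z,\cdot)$ is never trivial. At $x=0$ we get $e^{-zv_k(0)}\Phi^k_\pm\to E_\pm e^{-zv(0)}\Phi_\pm$. By the Laguerre--P\'olya theorem, \cite[Ch.~VIII]{L}, this limit has the stated form, and hence so has $E_\pm$.

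By \eqref{tr}, $(\log W)''(0)=-2\mu(\R)$. If the energies converge, then $(\log E_-E_+)''(0)=0$, which forces $E_\pm=1$. The eigenvalues then converge by Hurwitz's theorem. Their reciprocals converge in $\ell^2$ by \eqref{tr}, and the angles converge by \eqref{ang}.
\end{proof}

\section{Jacobi ellipsoidal coordinates}

The function $G$ has the form $c+\sum a_n/(1-z/\la_n)$ with $c,a_n\ge0$. The zeros of such a sum are Jacobi ellipsoidal coordinates, compare \cite[Section 5]{V}. We label the zeros $\nu_n$ of $\Phi_-\Phi_+$ in the same way as the eigenvalues, counting multiplicity. They come from the compression of $K$ to a hyperplane, so
\begin{equation}\label{int}
\la_n\le\nu_n\le\la_{n+1}\quad(n>0),\qquad\la_{n-1}\le\nu_n\le\la_n\quad(n<0),
\end{equation}
where missing terms are $\pm\infty$. Each $\nu_n$ belongs to $\sigma_-$ or to $\sigma_+$. For a double zero we assign one label to each set. Put
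$$
\Lambda(z)=\log\frac{\Phi_-(z)}{\Phi_+(z)}=\Big(\sum_{\nu\in\sigma_-}-\sum_{\nu\in\sigma_+}\Big)\Big[\log\Big(1-\frac z\nu\Big)+\frac z\nu\Big].
$$
Unless $\Phi_+(\la_n)=0$, we have $\theta_n=\mathrm{Re}\,\Lambda(\la_n)$. So the angles are Abel sums, and to recover $\Lambda$ from them is a Jacobi inversion problem. For $d\in\R^\sigma$ write $|d|_\sigma=\sup|d_\la|/\la^2$, and let $\Delta$ be the disc $|z|\le\frac14\min|\la_n|$.

\begin{thm}\label{est}
If $p$ and $\tilde p$ have the same nonempty spectrum $\sigma$, then
\begin{equation}\label{main}
|\Lambda(z)-\tilde\Lambda(z)|\le10\,|z|^2\,|\theta-\tilde\theta|_\sigma,\qquad z\in\Delta .
\end{equation}
\end{thm}

The proof rests on the finite--dimensional case of the following result.

\smallskip\noindent
{\bf Theorem.} \cite{E2} {\it Let $\sum_\sigma|\la|^{-1}<\infty$, $W_0=\prod_\sigma(1-z/\la)$ and $\epsilon_\la=-\sign(\la W_0'(\la))$. For every $\Theta\in\R^\sigma$ there is exactly one pair of real entire functions $P_\pm$ of exponential type zero such that $zP_-P_+/W_0$ is an $R$--function and
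\begin{equation}\label{cp}
P_\pm(0)=1,\qquad P_-(\la)=\epsilon_\la e^{\Theta_\la}P_+(\la),\quad\la\in\sigma .
\end{equation}
This pair depends continuously on $\Theta$.}

\smallskip
Let $\sigma$ be finite. Then
$$
G_0=\frac{P_-P_+}{W_0}=c+\sum_{\la\in\sigma}\frac{a_\la}{1-z/\la},\qquad c,a_\la\ge0,\quad c+\sum a_\la=1 .
$$
So $P_-P_+$ is a polynomial of degree at most $\#\sigma$, whose zeros satisfy \eqref{int}. On $\Delta$ we put
$$
h=\log(P_-/P_+),\qquad b=h'(0),\qquad\Lambda=h-bz,\qquad\theta_\la=\Theta_\la-b\la .
$$
For the multipeakon with data $(\sigma,\Theta)$ we have $P_\pm=J_\pm(\cdot,0)$, so by \eqref{b} this agrees with the earlier notation. By \eqref{int}, $|b|\le\sum_\sigma|\la|^{-1}$.

\begin{lem}\label{fin}
For finite $\sigma$ the map $\Theta\mapsto\theta$ is onto $\R^\sigma$, and \eqref{main} holds for any two solutions of \eqref{cp}.
\end{lem}

\begin{proof}
{\it Step 1. The differential of $h$.} Fix $\Theta$ and let $\tilde\Theta$ be close to it. By continuity $\deg\tilde P_\pm\ge\deg P_\pm$. Hence $\tilde P_-P_+$ and $P_-\tilde P_+$ have degree at most $\deg\tilde P_-\tilde P_+\le\#\sigma$. The rational function $(\tilde P_-P_+-P_-\tilde P_+)/W_0$ is therefore bounded at infinity, and it vanishes at $0$. Computing its residues from \eqref{cp}, we get
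$$
\frac{P_-\tilde P_+}{W_0}\big(e^{\tilde h-h}-1\big)=\sum_\la\big(e^{\tilde\Theta_\la-\Theta_\la}-1\big)\,\hat a_\la\,\frac z{\la-z},\qquad\hat a_\la=-\frac{P_-(\la)\tilde P_+(\la)}{\la W_0'(\la)} .
$$
As $\tilde\Theta\to\Theta$ we have $\hat a_\la\to a_\la$. So $h$ and $b$ are $C^1$ functions of $\Theta$, and
\begin{equation}\label{dh}
G_0\,dh=\sum_\la\frac{z\,a_\la}{\la-z}\,d\Theta_\la,\qquad db=\sum_\la\frac{a_\la}\la\,d\Theta_\la .
\end{equation}
Now use $d\theta_\la=d\Theta_\la-\la\,db$ and $\sum za_\la/(\la-z)=G_0-1$. The result is
$$
G_0\,d\Lambda=z^2\sum_\la\frac{a_\la}{\la(\la-z)}\,d\theta_\la .
$$
On $\Delta$ we have $|G_0|\ge\frac23$ and $|\la-z|\ge\frac34|\la|$. Thus, along every $C^1$ path in the variables $\Theta$,
\begin{equation}\label{inf}
|d\Lambda(z)|\le2|z|^2\,|d\theta|_\sigma .
\end{equation}
The map $\Theta\mapsto\theta$ degenerates where $c=0$, so some care is needed to integrate this inequality.

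{\it Step 2. The fibers.} Write $\boldsymbol\la$ for the vector $(\la)_{\la\in\sigma}$. On the line $\Theta+s\boldsymbol\la$ we have
$$
\theta=\Theta+\big(s-b(\Theta+s\boldsymbol\la)\big)\boldsymbol\la .
$$
By \eqref{dh}, the scalar factor has derivative $c\ge0$ in $s$. It takes all real values, since $b$ is bounded. So the map is onto, and each fiber is a point or a segment. By \eqref{inf}, $\Lambda$ is constant on each fiber. We may therefore write $\Lambda=\Lambda[\theta]$.

{\it Step 3. Monotone increments.} Let $d\in\R^\sigma$ satisfy $d_\la/\la>0$ for all $\la$. Consider the path $\Theta+\tau d+s\boldsymbol\la$, where $(\tau,s)$ starts at $(0,0)$ and solves
$$
\dot\tau=c,\qquad\dot s=\sum_\la a_\la d_\la/\la .
$$
The right sides are evaluated on the path. They are bounded and continuous, so a global solution exists by Peano's theorem. By \eqref{dh}, $\dot b=c\dot s+(1-c)\dot s=\dot s$. Hence $s$ is bounded, and the path projects to $\theta+\tau d$. Also $\dot\tau\ge0$ and $\dot\tau+\dot s\ge\min(1,\min d_\la/\la)>0$, so $\tau$ reaches the value $1$. Integrating \eqref{inf}, we obtain
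$$
|\Lambda[\theta+d]-\Lambda[\theta]|\le2|z|^2|d|_\sigma .
$$

{\it Step 4. General increments.} For any $d\ne0$ put $d^*_\la=2|d|_\sigma\,\la|\la|$. Step 3 applies to $d^*$ and to $d+d^*$, whose norms are at most $2|d|_\sigma$ and $3|d|_\sigma$. Comparing both $\Lambda[\theta]$ and $\Lambda[\theta+d]$ with $\Lambda[\theta+d+d^*]$ gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
Take a large $T$ with $\pm T\notin\sigma$, and put $\sigma_T=\sigma\cap[-T,T]$. Call $\nu_n$ {\it inner} if $\la_n\in\sigma_T$, and {\it outer} otherwise. Let $P_\pm=\prod(1-z/\nu)$, the product being over the inner zeros in $\sigma_\pm$. Split $\Lambda=\Lambda_{in}+\Lambda_{out}$ accordingly.

An outer zero satisfies $|\nu_n|\ge|\la_n|>T$. So $\Lambda_{out}$ is analytic for $|z|\le T$, and expansion of the logarithms gives
$$
|\Lambda_{out}(z)|\le\varepsilon(T)|z|^2,\qquad\varepsilon(T)=\sum_{|\la|>T}\frac{\omega(T/|\la|)}{\la^2},\qquad\omega(s)=\sum_{i\ge2}\frac{s^{i-2}}i .
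$$
The function $\omega$ increases on $(0,1)$ and has integral $1$. So its mean over any interval $(0,s)$ with $s\le1$ is at most $1$. It follows that
$$
\frac1S\int_S^{2S}\varepsilon(T)\,dT\le2\sum_{|\la|>S}\la^{-2}\longrightarrow0,\qquad S\to\infty .
$$
Hence $\varepsilon(T)\to0$ along some sequence $T\to\infty$.

Let $W_0=\prod_{\sigma_T}(1-z/\la)$. By \eqref{int}, $zP_-P_+/W_0$ is an $R$--function. On $[-T,T]$ the quotients $\Phi_\pm/P_\pm$ and $W/W_0$ are positive. So the relations $\Phi_-(\la_n)=\eta_n\Phi_+(\la_n)$ show that $P_\pm$ solve \eqref{cp} for $\sigma_T$, with
$$
\Theta_\la=\theta_\la+b\la-\Lambda_{out}(\la),\qquad b=(P_-/P_+)'(0).
$$
The renormalized angles of this finite problem are $\theta_\la-\Lambda_{out}(\la)$, and its function $\Lambda$ is $\Lambda_{in}$. The same holds for $\tilde p$, with the same $\varepsilon(T)$. By Lemma \ref{fin},
$$
|\Lambda-\tilde\Lambda|\le10|z|^2\big(|\theta-\tilde\theta|_\sigma+2\varepsilon(T)\big)+2\varepsilon(T)|z|^2 .
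$$
It remains to let $T\to\infty$ along the chosen sequence.
\end{proof}

\section{The spectral class}

In this section we prove Theorem \ref{A}. The trace formula is \eqref{tr}, and the continuity of the map is part of Lemma \ref{lim}.

We use the uniqueness theorem of Eckhardt and Kostenko, \cite[Section 6]{EK2}, which rests on the theory of de Branges. Consider a string
$$
-\partial_\xi^2u=z\,wu+z^2\upsilon u\quad\text{on }[0,\infty),
$$
where $w\in H^{-1}_{loc}$ is real and $\upsilon$ is a nonnegative measure. The theorem says that the Weyl function $\partial_\xi u(-0)/(zu(0))$ determines $w$ and $\upsilon$. Here $u$ is the solution with $\partial_\xi u\in L^2$ and $u\in L^2(\upsilon)$.

The substitution $\xi=e^{|x|}-1$, $u=e^{|x|/2}f$ turns \eqref{sp} on $\R_\pm$ into such a string, see \cite[Section 7]{EK4}. By \eqref{init}, its Weyl function is $M_\pm$ plus a real constant. Adding point masses to $w$ and $\upsilon$ at $\xi=0$ adds a linear function of $z$ to the Weyl function. Therefore {\it the poles and residues of $M_\pm$ determine $m$ and $\beta$ on $\R_\pm$.}

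\begin{proof}[Injectivity]
Let $p$ and $\tilde p$ have the same data $(\sigma,\theta)$. If $\sigma$ is empty, both are zero by \eqref{tr}. Otherwise Theorem \ref{est} gives $\Phi_-/\Phi_+=\tilde\Phi_-/\tilde\Phi_+$, so
$$
\frac G{\tilde G}=\frac{\Phi_-\Phi_+}{\tilde\Phi_-\tilde\Phi_+}=\Big(\frac{\Phi_+}{\tilde\Phi_+}\Big)^2 .
$$
Hence the numbers of zeros of $\Phi_-\Phi_+$ and of $\tilde\Phi_-\tilde\Phi_+$ in any interval with one end at $0$ differ by an even integer. By \eqref{int} they differ by at most one, so they are equal. This gives $\sigma_\pm=\tilde\sigma_\pm$ and $G/\tilde G=e^{2z(v(0)-\tilde v(0))}$. A quotient of two $R$--functions has bounded argument in the upper half--plane. Therefore $v(0)=\tilde v(0)$, $\Phi_\pm=\tilde\Phi_\pm$ and $G=\tilde G$.

By \eqref{G}, the function $G$ determines the residues of $M_-+M_+$. This gives $\rho^\pm_\nu$ whenever $\nu$ lies in only one of the sets $\sigma_\pm$. If $\nu$ lies in both, it gives the sum $\rho^-_\nu+\rho_\nu^+$. In that case both $\phi_\pm(\nu,\cdot)$ vanish at $0$, so $\nu=\la_n$ for some $n$, and their quasi--derivatives have no jump at $0$. Formulas \eqref{init} and \eqref{ang} then yield
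$$
e^{\theta_n}=\frac{\rho_\nu^-\,|\Phi_-'(\nu)|}{\rho_\nu^+\,|\Phi_+'(\nu)|}.
$$
So all the numbers $\rho_\nu^\pm$ are determined.

Thus $m=\tilde m$ and $\beta=\tilde\beta$ off the origin. The difference $v-\tilde v$ is a multiple of $e^{-|x|}$ which vanishes at $0$, so $v=\tilde v$. Now $M_\pm=\tilde M_\pm$ by \eqref{init}, and $\beta(\{0\})=\tilde\beta(\{0\})$ by \eqref{G}.
\end{proof}

\begin{proof}[Surjectivity and continuity of the inverse]
Suppose that the data of $p_k\in\E$ converge to $(\sigma,\theta)\in\mathcal S$. Then the energies converge to $\frac12\sum_\sigma\la^{-2}$, and $W_k$ converges to $W_\sigma=\prod_\sigma(1-z/\la)e^{z/\la}$. Let $p$ be the local limit of a subsequence. By Lemma \ref{lim} we may assume that $W_\sigma=E_-E_+W$, where $W$ belongs to $p$. Passing to the limit in \eqref{ang}, we get
\begin{equation}\label{limc}
E_-(\la_n)\,\phi_-(\la_n,\cdot)=\pm e^{\theta_n}E_+(\la_n)\,\phi_+(\la_n,\cdot),\qquad\la_n\in\sigma .
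\end{equation}
If one of the numbers $E_\pm(\la_n)$ vanished, then so would the other, and $W_\sigma$ would have a double zero. Hence $E_\pm$ have no zeros. Since $W_\sigma$ has no Gaussian factor, $E_\pm=1$.

So $p$ has the data $(\sigma,\theta)$, and by \eqref{tr} no energy is lost. By injectivity, the whole sequence converges to $p$ in $\E$.

Finally, let $(\sigma,\theta)\in\mathcal S$ be arbitrary. By Lemma \ref{fin} there is a multipeakon with spectrum $\sigma_T$ and renormalized angles $\theta|_{\sigma_T}$. As $T\to\infty$ these data converge to $(\sigma,\theta)$, and the argument above applies.
\end{proof}

In particular, multipeakons are dense in $\E$. Hence so are the multipeakons with $\beta=0$, and so are the data with $m\in C_c^\infty$.

\section{Poisson bracket. Dynamics of the angles}

We now prove Theorem \ref{B}. The computation of the bracket is that of \cite[Sections 6 and 7]{V}, arranged so that the sign of $m$ plays no role. Let $m\in C_c^\infty$. Near $+\infty$ write
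$$
J_-=A(z)e^{x/2}+B(z)e^{-x/2}.
$$
The $\la_n$ are the simple zeros of $A$, and $\Theta_n=\log|B(\la_n)|$.

\begin{lem}
We have $\{A(z),A(w)\}=\{B(z),B(w)\}=0$ and
$$
\{B(z),A(w)\}=\frac{zw}{z-w}\big(B(z)A(w)-A(z)B(w)\big).
$$
\end{lem}

\begin{proof}
Let $Y$ be the solution equal to $e^{x/2}$ near $+\infty$. Variation of constants gives $\delta A/\delta m=-zJ_+J_-$ and $\delta B/\delta m=zYJ_-$. For solutions $f_1,f_2$ at $z$ and $g_1,g_2$ at $w$ we have $D[f_i,g_i]=(z-w)mf_ig_i$. Consequently
$$
\int f_1f_2\,(mD+Dm)\,g_1g_2\,dx=\frac{[f_1,g_1][f_2,g_2]}{z-w}\bigg|_{-\infty}^{+\infty}.
$$
Take $f_2=J_-(z,\cdot)$ and $g_2=J_-(w,\cdot)$. Their Wronskian is $0$ near $-\infty$, and it is $B(z)A(w)-A(z)B(w)$ near $+\infty$. There $[f_1,g_1]$ is a Wronskian of the functions $e^{\pm x/2}$, and the three formulas follow.
\end{proof}

The lemma implies the Atiyah--Hitchin bracket of \cite{V} for the Weyl function $B/A$. Since $\delta\la_k=-\delta A(\la_k)/A'(\la_k)$, it also gives $\{\la_n,\la_k\}=0$ and
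$$
\{B(z),\la_k\}=\frac{z\la_k\,A(z)B(\la_k)}{(z-\la_k)A'(\la_k)} .
$$
At $z=\la_n$ the right side equals $\la_k^2B(\la_k)\delta_n^k$. Thus $\{\Theta_n,I_k\}=\delta_n^k$ and $\{\Theta_n,\Theta_k\}=0$. By \eqref{ren}, $\vartheta_n=\Theta_n-I_j\Theta_j/I_n$, and the canonical relations of Theorem \ref{B} follow.

The rest of Theorem \ref{B} is the case $x=0$ of the next lemma. We denote by $\theta_n(x,t)$ the angles of the translate $(v(\cdot+x,t),\mu_t(\cdot+x))$.

\begin{lem}\label{dyn}
For $v_0\in H^1$ the spectrum of $p(t)$ is constant, and
$$
\theta_n(x,t)=\theta_n(0,0)+\frac t{2\la_n}-x+2\la_n\Big(\int_0^xv_0\,dy-\int_0^tQ(x,s)\,ds\Big).
$$
\end{lem}

\begin{proof}
Suppose first that $v_0$ is a multipeakon. The flow and the translation add $t/(2\la_n)-x$ to $\Theta_n$. By \eqref{ch}, the function $b(x,t)=\int\sign(y-x)\,v(y,t)\,dy$ satisfies $Db=-2v$ and $b^\bullet=2Q$. So the formula follows from \eqref{ren}.

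In general, take multipeakons $v_0^k\to v_0$ in $H^1$. Then $v^k(t)\to v(t)$ weakly in $H^1$, and $\mu_t^k(\R)\to\|v_0\|^2$. For almost every $t$ we have $\|v(t)\|=\|v_0\|$. For these $t$ the convergence of $v^k(t)$ is strong and $\beta^k_t(\R)\to0$, so $p_k(t)\to p(t)$ in $\E$. Moreover $Q^k(x,s)\to Q(x,s)$ boundedly for almost every $s$. By Lemma \ref{lim} the assertion holds for almost every $t$. By the continuity of $p(t)$ it holds for all $t$.
\end{proof}

\section{The last angle}

\begin{proof}[Proof of Theorem \ref{C}]
(a) Consider the points whose spectrum is $\sigma$ or one of the sets $\sigma_T$. On them define $b$ by the left side of \eqref{b}, and put $\Theta_n=\theta_n+\la_nb$. By \eqref{int}, the terms of these series are dominated by $|\la_n|^{-1}$. With Lemma \ref{lim}, this shows that $b$ is bounded and continuous. So each $\Theta_n$ is continuous.

For $p\in\E_\sigma$ the products $P_\pm=\prod_{\sigma_\pm}(1-z/\nu)$ solve \eqref{cp}. By the theorem of \cite{E2}, $\Theta$ determines $P_\pm$. Hence it determines $b$, then $\theta$, and then $p$.

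Next, let $p_k$ have spectrum $\sigma$, or spectra $\sigma_{T_k}$ with $T_k\to\infty$. Suppose that $\Theta_n(p_k)\to\Theta_n$ for every $n$. Along a subsequence $b(p_k)$ converges. Then the angles $\theta_n(p_k)$ converge, and by Theorem \ref{A} the points $p_k$ converge to some $p\in\E_\sigma$. By continuity $\Theta(p)=\Theta$. This proves that the map is onto and that its inverse is continuous.

If $p=v_0\in H^1$, we can choose the $p_k$ to be multipeakons with $\beta=0$, so that they converge in $H^1$. As in Lemma \ref{dyn}, the law $\Theta_n^\bullet=1/(2\la_n)$ passes to the limit.

(b) Let $p$ have the data $(\sigma,\theta)$, and fix $k$. Put
$$
s=\sum_{|\la|\le k}|\la|^{-1},\qquad S=\sum_{k<|\la|\le T}|\la|^{-1},
$$
and choose $T$ so large that $S\ge s+k+1$. Consider the multipeakon with spectrum $\sigma_T$ whose renormalized angles are $\theta_\la$ for $|\la|\le k$, and $L\sign\la$ for $k<|\la|\le T$.

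Let $L\to+\infty$. Since $b$ stays bounded, $\Theta_\la\sign\la\to+\infty$ for $k<|\la|\le T$. Along a subsequence the polynomials $P_\pm$ converge. By \eqref{cp}, the limit of $P_+$ vanishes at the positive eigenvalues in this range, and the limit of $P_-$ vanishes at the negative ones. These zeros contribute exactly $S$ to the left side of \eqref{b}. By \eqref{int}, the sum of $|\nu|^{-1}$ over all zeros is at most $s+S$. So the other zeros contribute at most $s$ in absolute value.

Hence $b\ge k$ for some large $L$. Call this multipeakon $p_k^+$. In the same way $L\to-\infty$ produces $p_k^-$ with $b\le-k$. Both sequences converge to $p$ by Theorem \ref{A}. For $|\la_n|\le k$, formula \eqref{ren} gives $|\Theta_n(p_k^+)-\Theta_n(p_k^-)|\ge2k|\la_n|$.
\end{proof}

\section{Trains of peakons}

As in \cite{ET2}, we follow one eigenvalue and let the coupling constants of the others tend to zero or to infinity. What is new is the control of the term proportional to $\la_n$ in Lemma \ref{dyn}.

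\begin{proof}[Proof of Theorem \ref{D}]
Put $V(x,t)=\int_0^tQ(x,s)\,ds$. By \eqref{ch}, $DV=v_0-v(t)$. Also $Q\ge0$ and $\int Q\,dx\le\frac32\|v_0\|^2$. Therefore
$$
\sup_x|V|^{3/2}\le\tfrac32\|V\|_{L^1}^{1/2}\|DV\|_{L^2}=O(|t|^{1/2}).
$$
By Lemma \ref{dyn}, uniformly in $x$ as $|t|\to\infty$,
\begin{equation}\label{as}
\theta_n(x,t)=\frac t{2\la_n}-x+2\la_n\int_0^xv_0\,dy+O(|t|^{1/3}).
\end{equation}
The integral of $v_0$ over an interval of length $l$ is $O(\sqrt l)$. So the continuous function $\theta_n(\cdot,t)$ has a zero $x_n(t)$, and $x_n(t)=t/(2\la_n)+O(|t|^{1/2})$. If we replace $x_n(t)$ by $t/(2\la_n)$ in the upper limit of the integral, we make an error $O(|t|^{1/4})$. Thus $x_n(t)$ satisfies \eqref{pos}. For $k\ne n$, formula \eqref{as} gives
$$
\theta_k(x_n(t),t)=\frac t2\Big(\frac1{\la_k}-\frac1{\la_n}\Big)+O(|t|^{1/2}).
$$

Let $t\to+\infty$; the other direction is the same. Let $p_\infty$ be a local limit of the translates of $p(t)$ by $x_n(t)$, along some sequence of times. By Lemma \ref{lim}, $W=E_-E_+W_\infty$.

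If $1/\la_k>1/\la_n$, then $|\eta_k|\to\infty$, and \eqref{ang} forces $E_+(\la_k)=0$. If $1/\la_k<1/\la_n$, then $\eta_k\to0$ and $E_-(\la_k)=0$. At $\la_n$ we have \eqref{limc} with $\theta_n=0$, so $E_\pm(\la_n)\ne0$ as before. The function $W$ has simple zeros and no Gaussian factor. These facts therefore determine $E_\pm$ completely.

It follows that $p_\infty$ has the single eigenvalue $\la_n$, with the angle $\log|E_+(\la_n)/E_-(\la_n)|$. By Theorem \ref{A}, $p_\infty$ is a peakon $e^{-|x-d_n|}/(2\la_n)$, and $d_n$ does not depend on the sequence of times. Put $q_n=x_n+d_n$. Then $v(q_n(t),t)\to1/(2\la_n)$.

The $H^1$ scalar product of $v$ with $e^{-|\cdot-q|}$ equals $2v(q)$. Also $|q_n-q_k|\to\infty$ for $n\neq k$. Expanding the square, we obtain
$$
\Big\|v(t)-\sum_{n\in N}\frac{e^{-|\cdot-q_n(t)|}}{2\la_n}\Big\|^2=\|v(t)\|^2-\sum_{n\in N}\frac1{2\la_n^2}+o(1).
$$
It remains to use $\|v(t)\|^2+\beta_t(\R)=\frac12\sum\la_n^{-2}$.
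\end{proof}

\section{Mixed boundary conditions}

Let $\int|m|\,e^{|x|}dx<\infty$. In \cite{V} there are canonical variables and flows for two families of mixed boundary conditions, with parameters $C\le l$ and $F>-1/l$. Here $l<4$ is the length of the interval free of mass at the left end of the string. Related flows are studied in \cite{CGS}. We show that for $C\le l$ and for $F>-\frac14$ these variables are covered by our theorems, and the sign of $m$ may be arbitrary.

In the variable $y=e^x$, the function $y^{1/2}f$ solves a string equation on $y>0$ with density $y^{-2}m$. The mixed condition selects the solution with the same initial data as $y-a$ at $y=0$, where
$$
a=\frac C{4-C}\qquad\text{or}\qquad a=-\frac1{1+4F}.
$$
In the stated range $m$ vanishes wherever $y\le a$. The string equation is invariant under translation of $y$. So we put
$$
\tilde x=\log(e^x-a),\qquad\tilde m(\tilde x)=(1-ae^{-x})^2\,m(x),
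$$
and extend $\tilde m$ by zero to the whole $\tilde x$--line. The mixed spectrum of $m$ is then the spectrum of $\tilde m$. The bracket \eqref{pb} is unchanged, because $\tilde m\,d\tilde x^2=m\,dx^2$. Since $\int|\tilde m|\,d\tilde x<\infty$, the operator $K$ for $\tilde m$ is of trace class, and Theorem \ref{C}(a) applies.

Each of these hierarchies is thus the CH hierarchy in the coordinate $\tilde x$. Its flows are translations of $\Theta$, so they exist for all time on the spectral class of $\tilde m$. They need not stay in the original phase space. Indeed, for $a<0$ the $x$--line is only the half--line $\tilde x>\log|a|$. By Theorem \ref{D}, every nonzero solution of the second flow of the hierarchy leaves this half--line in at least one direction of time.

The remaining range $-1/l<F\le-\frac14$ of \cite{V} is not reached by this substitution, and we make no claim about it.

\end{document}
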